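\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{problem}{Problem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hl}{\hat{\lambda}}

\title{The Davenport--Schmidt problem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  For $\theta \in \RR^m$, let $\hl_n(\theta)$ be the uniform exponent of
  simultaneous rational approximation to the monomials of degree at most
  $n$ in $\theta$, which are assumed to be linearly independent over
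  $\QQ$. For $m=1$, the question of the largest value of this exponent
  goes back to Davenport and Schmidt, and the answer is known only for
  $n \le 2$. We prove that for all $m \ge 2$ and all $n \ge 1$ the
  largest value is $1/n$. This gives the uniform exponent of every
  Veronese variety of dimension at least two. We deduce that the optimal
  exponent of approximation to such points $\theta$ by hypersurfaces of
  degree $n+1$ with a prescribed leading form is $n+1$. In one variable
  this is the problem of approximation by algebraic integers, where the
  corresponding statement is false.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $m$ and $n$ be positive integers. We call a point
$\theta = (\theta_1, \dots, \theta_m)$ of $\RR^m$ \emph{admissible} if it
is not a zero of any non-zero integer polynomial of total degree at most
$n$. For a family of integers $y = (y_a)$, indexed by the
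$a \in \ZZ_{\ge 0}^m$ with $a_1 + \dots + a_m \le n$, put
\[
  \norm{y} = \max_a |y_a|, \qquad L(y) = \max_a |y_0 \theta^a - y_a|,
\]
where $\theta^a = \theta_1^{a_1} \cdots \theta_m^{a_m}$. We study the
function and the exponent
\[
  \psi_{n,\theta}(X) = \min \{ L(y) : 0 < \norm{y} \le X \}, \qquad
  \hl_n(\theta) = \liminf_{X \to \infty}
  \frac{-\log \psi_{n,\theta}(X)}{\log X}.
\]

For $m=1$, this exponent was first considered by Davenport and Schmidt
\cite{DS}. They showed that an upper bound for $\hl_n(\theta)$ produces
good approximations to $\theta$ by algebraic integers of degree at most
$n+1$, and they proved that $\hl_n(\theta) \le 1/\lfloor n/2 \rfloor$ for
$n \ge 2$. This was refined by Laurent \cite{Lau} and later by Po\"els
and Roy \cite{PR2}, whose bound has the shape $1/(n/2 + c\sqrt{n})$.
Apart from the easy case $n=1$, the optimal bound is known only for
$n=2$. It is then $(\sqrt5-1)/2$, by \cite{DS} and a construction of Roy
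\cite{Roy1}.

The question makes sense for any real projective variety $V$ defined over
$\QQ$. One defines the uniform exponent of a point of $V$ as above, with
its coordinates in place of the monomials $\theta^a$. The problem is to
compute the supremum $\hl(V)$ of this exponent over the points of $V$
whose coordinates are linearly independent over $\QQ$; see
\cite{Roy3, PR1, Poe}. Roy \cite{Roy3} solved it for conics. Po\"els and
Roy \cite{PR1}, completing work of Kleinbock and Moshchevitin \cite{KM},
solved it for quadratic hypersurfaces. Po\"els \cite{Poe} found a class
of varieties with many rational lines, including the Grassmannians, for
which the trivial bound $\hl(V) \le 1$ is attained. We know of no other
determination of $\hl(V)$ for a geometrically irreducible variety of
degree greater than one.

Here we solve the problem for all Veronese varieties of dimension
$m \ge 2$. For these, the upper bound available so far was the one
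obtained by forgetting all variables but one, which is $(2-o(1))/n$. The
true value turns out to be $1/n$. Our results say nothing new about the
case $m=1$.

\section{Results}
\label{sec:results}

Our main theorem determines the optimal rate of uniform approximation up
to an arbitrarily slowly growing factor.

\begin{thm}
  \label{thm:main}
  Let $m \ge 2$ and $n \ge 1$. Every admissible point $\theta \in \RR^m$
  satisfies
  \begin{equation}
    \label{eq:main}
    \limsup_{X \to \infty} X^{1/n} \psi_{n,\theta}(X) > 0.
  \end{equation}
  Conversely, if $\varphi(X)$ tends to infinity with $X$, there are
  uncountably many $\theta \in \RR^m$ with algebraically independent
  coordinates such that $\psi_{n,\theta}(X) \le \varphi(X) X^{-1/n}$ for
  all large $X$. In particular, the maximum of $\hl_n(\theta)$ over the
  admissible points is $1/n$.
\end{thm}

The substance of the theorem is \eqref{eq:main}, which is proved in
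Sections \ref{sec:algebra} to \ref{sec:upper}. The maximum is attained at
explicit points, for instance at the one with coordinates
\[
  \theta_j = \sum_{i \ge 1,\ i \equiv j \ (\mathrm{mod}\ m)} 2^{-i!},
  \qquad j = 1, \dots, m.
\]
The same points give the following more general statement, established in
Section \ref{sec:examples}.

\begin{cor}
  \label{cor:varieties}
  Let $m \ge 2$ and let $f_0, \dots, f_M \in \ZZ[t_1, \dots, t_m]$ be
  linearly independent polynomials of degree at most $n$ in each
  variable. Suppose that their span over $\QQ$ contains all polynomials
  in $t_1, t_2$ of total degree at most $n$. Let $V$ be the Zariski
  closure of the image of $(f_0 : \dots : f_M)$ in $\PP^M(\RR)$. Then
  $\hl(V) = 1/n$.
\end{cor}

Besides the Veronese varieties, this covers the $n$-th Veronese embedding
of any Grassmannian of dimension at least two, since the minors of a
matrix have degree at most one in each entry. It also covers the product
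$\PP^{m_1} \times \dots \times \PP^{m_s}$ embedded by the forms of
multidegree $(n_1, \dots, n_s)$, where $n = n_1 \ge \dots \ge n_s$,
provided that $m_1 \ge 2$ or $n_1 = n_2$.

We next turn to the application for which Davenport and Schmidt
introduced their exponent. Let $H(P)$ be the largest absolute value of
the coefficients of a polynomial $P$. An algebraic integer of degree
$n+1$ is a zero of an integer polynomial with leading term $t^{n+1}$.
Approximation by algebraic numbers was extended to several variables by
Schmidt \cite{Sch2}, in the form of approximation by hypersurfaces. The
counterpart of integrality in this setting is to prescribe the leading
form, that is, the homogeneous part of highest degree.

\begin{thm}
  \label{thm:hyper}
  Let $m \ge 2$ and $n \ge 1$. Let $F \in \ZZ[t_1, \dots, t_m]$ be a
  non-zero form of degree $n+1$, and let $\mathcal{P}_F$ be the set of
  integer polynomials with leading form $F$.
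  \begin{enumerate}[\upshape (i)]
  \item For every admissible $\theta \in \RR^m$, there are $c>0$ and
    infinitely many $Q \in \mathcal{P}_F$ having a zero
    $\alpha \in \RR^m$ with $|\theta - \alpha| \le c \, H(Q)^{-n-1}$.
  \item There is a point $\theta \in \RR^m$ with algebraically
    independent coordinates such that, for every $\epsilon > 0$, we have
    $|\theta - \alpha| \ge H(Q)^{-n-1-\epsilon}$ for all zeros
    $\alpha \in \CC^m$ of all $Q \in \mathcal{P}_F$ of sufficiently large
    height.
  \end{enumerate}
\end{thm}

For $m=1$, assertion (i) was long expected to hold, until Roy \cite{Roy2}
disproved it for $n=2$. Theorem \ref{thm:hyper}, proved in Section
\ref{sec:hyper}, shows that the expected exponent is the correct one as
soon as there are two variables.

Two questions are left unanswered by these results.

\begin{problem}
  Is the upper limit in \eqref{eq:main} always infinite?
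\end{problem}

\begin{problem}
  What is $\hl(V)$ when $V$ is $\PP^1 \times \PP^1$, embedded by the
  forms of bidegree $(n_1,n_2)$ with $n_1 > n_2$?
\end{problem}

The proof of \eqref{eq:main} starts as in \cite{DS} and \cite{Lau}. A
good approximation $y$ has a Hankel matrix of small rank, so it satisfies
polynomial relations, and a relation of small height passes from one best
approximation to the preceding one. In two variables the relations define
a finite subscheme of the plane, or a line together with such a scheme.
Our main point is a height inequality for these schemes which is just
strong enough at the exponent $1/n$, unless most of the scheme lies on a
line. From it we deduce that all best approximations of large norm lie
over one and the same rational line, which is impossible.

In what follows, the constants implied by $\ll$, $\asymp$ and $O(\cdot)$
depend only on the fixed data, such as $m$, $n$, $\theta$ and $F$. We put
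\[
  k = \lfloor n/2 \rfloor, \qquad k' = n-k.
\]

\section{Functionals of small rank on ternary forms}
\label{sec:algebra}

This section is purely algebraic. Its methods are standard in the theory
of catalecticant matrices, for which we refer to \cite{IK}. We give
proofs because the borderline cases matter to us.

Let $S = \QQ[x_0,x_1,x_2]$ and let $S_j$ be the space of forms of degree
$j$. For a homogeneous ideal $I$, put
\[
  \chi_I(j) = \dim S_j/I_j, \qquad
  g_I(j) = \dim S_j/(I_j + \ell S_{j-1}),
\]
where $\ell \in S_1$ is a general linear form.

\begin{lem}
  \label{lem:green}
  Let $I$ be a homogeneous ideal and let $j \ge 1$.
  \begin{enumerate}[\upshape (i)]
  \item If $\chi_I(j) \le 2j$, then $g_I(j) \le 1$. If $\chi_I(j) \le j$,
    then $g_I(j) = 0$.
  \item If $g_I(j) \le 1$, then $g_I(j+1) \le g_I(j)$.
  \item If $g_I(j) = g_I(j+1) = 1$, then the elements of $I_{j+1}$ have a
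    common linear factor in $S$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Green's restriction theorem \cite{Gre} states that if
  $\chi_I(j) = \sum_{i=1}^j \binom{c_i}{i}$ with
  $c_j > \dots > c_1 \ge 0$, then $g_I(j) \le \sum_i \binom{c_i-1}{i}$,
  where $\binom{c}{i} = 0$ for $c<i$. If $\chi_I(j) \le j$, then
  $c_i \le i$ for all $i$. If $j < \chi_I(j) \le 2j$, then $c_j = j+1$
  and $c_i \le i$ for $i<j$. This gives (i).

  Let $\bar I$ be the image of $I$ in $\bar S = S/(\ell) = \QQ[s,t]$.
  Assertion (ii) is clear when $g_I(j) = 0$. Suppose that $g_I(j) = 1$,
  and let $\phi$ be a non-zero functional on $\bar S_{j+1}$ which
  vanishes on $\bar I_{j+1}$. The functionals $P \mapsto \phi(sP)$ and
  $P \mapsto \phi(tP)$ vanish on $\bar I_j$, so they are linearly
  dependent. Hence $\phi$ vanishes on the multiples of some non-zero
  linear form, and is proportional to the evaluation at a point. This
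  point is the unique common zero of $\bar I_j$, and (ii) follows. Under
  the assumption of (iii), we see also that $I_{j+1}$ has a zero on a
  general line. The greatest common divisor of its elements is then
  non-constant, and its degree is at most $g_I(j+1) = 1$.
\end{proof}

By a \emph{finite scheme} we mean a zero-dimensional or empty closed
subscheme $Z$ of $\PP^2$ defined over $\QQ$. We write $I(Z)$ for its
saturated ideal and $m_p$ for its multiplicity at a complex point $p$.
Its length is $r = \sum_p m_p$. Suppose that $r \ge 1$. We shall use the
following standard facts (see \cite[Chapter 1]{IK}). The function
$\chi_{I(Z)}$ has first difference $g_{I(Z)}$. It increases strictly
until it reaches the value $r$, in a degree $\rho(Z) \le r-1$, and is
constant afterwards. The ideal $I(Z)$ is generated in degrees at most
$\rho(Z)+1$. Finally, $\rho(Y) \le \rho(Z)$ for every non-empty subscheme
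$Y$ of $Z$.

The next lemma is a form of the classical principle that few points which
fail to impose independent conditions lie mostly on a line or on a conic.

\begin{lem}
  \label{lem:types}
  Let $Z$ be a finite scheme of length $r \ge 1$, and put
  $\rho = \rho(Z)$. Then $Z$ is of one of the following types.
  \begin{enumerate}[\upshape (a)]
  \item We have $r \ge 2\rho+1$.
  \item We have $r = 2\rho \ge 4$. The scheme $Z$ is the complete
    intersection of coprime forms $C \in S_2$ and $G \in S_\rho$, and
    $I(Z)_\rho = C S_{\rho-2} \oplus \QQ G$.
  \item We have $r \le 2\rho$. There are a non-zero $\Lambda \in S_1$,
    vanishing at some point of $Z$, and a finite scheme $Z'$ of length
    $r-\rho-1$ such that
    \[
      I(Z)_\rho = \Lambda I(Z')_{\rho-1}, \qquad
      \Lambda I(Z') \subseteq I(Z).
    \]
  \end{enumerate}
\end{lem}

\begin{proof}
  Write $g = g_{I(Z)}$ and suppose that $r \le 2\rho$. The integers
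  $g(0) = 1, g(1), \dots, g(\rho)$ are positive and have sum $r$. So
  $g(j) = 1$ for some $j$ with $1 \le j \le \rho$, and then $g(\rho) = 1$
  by Lemma \ref{lem:green}(ii). If $\rho = 1$, then $I(Z)_1$ is spanned
  by one linear form. If $\rho \ge 2$ and $g(\rho-1) = 1$, then
  $I(Z)_\rho$ has a common linear factor by Lemma \ref{lem:green}(iii).

  In the remaining case the sequence is $1,2,\dots,2,1$. Then $r = 2\rho$
  and $\chi_{I(Z)}(2) \le 5$, so $I(Z)$ contains a non-zero quadratic
  form $C$. Counting dimensions gives
  $I(Z)_\rho = C S_{\rho-2} \oplus \QQ G$ for some $G$. If $C$ and $G$
  are coprime, they define a scheme of length $2\rho$ containing $Z$, and
  (b) holds. If not, $I(Z)_\rho$ again has a common linear factor.

  Suppose therefore that $\Lambda \in S_1$ divides all of $I(Z)_\rho$.
  The ideal $I(Z):\Lambda$ is saturated, and so it is the ideal of a
  finite scheme $Z'$. The two displayed relations hold, and the first one
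  gives
  \[
    \chi_{I(Z')}(\rho-1) = r-\rho-1 \le \rho-1 .
  \]
  Thus $\chi_{I(Z')}$ has reached its final value in degree $\rho-1$, and
  $Z'$ has length $r-\rho-1$. Since $Z' \ne Z$, the form $\Lambda$
  vanishes at a point of $Z$.
\end{proof}

Let $y$ be a linear functional on $S_N$. For $P \in S_j$ with $j \le N$,
let $Py$ be the functional $R \mapsto y(PR)$ on $S_{N-j}$. The forms $P$
with $Py = 0$, together with all forms of degree greater than $N$, span
an ideal $I(y)$. Put $A = S/I(y)$, $\chi_y = \chi_{I(y)}$ and
$g_y = g_{I(y)}$. The functional $y$ induces a perfect pairing between
$A_j$ and $A_{N-j}$. Hence $\chi_y(j) = \chi_y(N-j)$ and, for
$0 \le j < N$ and general $\ell$,
\begin{equation}
  \label{eq:duality}
  \ell : A_j \to A_{j+1} \text{ is injective}
  \iff g_y(N-j) = 0.
\end{equation}
The following is a variant of the flat extension theorem of Curto and
Fialkow \cite{CF}.

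\begin{lem}
  \label{lem:flat}
  Let $y$ be a non-zero functional on $S_N$ and let $1 \le j \le N/2$.
  Suppose either that $g_y(j) = 0$, or that $N = 2j+1$, $g_y(j) = 1$ and
  $g_y(j+1) = 0$. Then there is a finite scheme $Z$ of length $\chi_y(j)$
  such that $\rho(Z) \le j$ and $I(Z) \subseteq I(y)$, with equality in
  all degrees up to $j+1$.
\end{lem}

\begin{proof}
  Choose coordinates in which $x_0$ is general. In both cases $g_y$
  vanishes from degree $\min\{j+1,N-j\}$ onwards. By \eqref{eq:duality},
  the map $x_0 : A_i \to A_{i+1}$ is injective for $i \le j$, and it is
  bijective for $i=j$. Define endomorphisms of $A_j$ by
  $M_a = x_0^{-1} x_a$ for $a = 1,2$. Their commutator vanishes on
  $x_0 A_{j-1}$, so its rank is at most $g_y(j)$. In the first case it is
  therefore zero. In the second case, $M_1$ and $M_2$ are self-adjoint
  for the non-degenerate symmetric form $(P,R) \mapsto y(x_0PR)$ on
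  $A_j$. The commutator is then skew-adjoint, so its rank is even, and
  again it is zero.

  Let $w$ be the class of $x_0^j$. Induction on $i$ shows that
  \[
    x_0 \cdot P(1,M_1,M_2)w = x_0^{j+1-i} P \quad \text{in } A_{j+1}
  \]
  for all $P \in S_i$ with $i \le j+1$. Hence $A_j$ is a cyclic
  $\QQ[t_1,t_2]$-module generated by $w$. Its annihilator defines a
  finite scheme $Z$ of length $\chi_y(j)$ in the chart $x_0 \ne 0$. By
  the same formula and the injectivity of $x_0$, we have
  $I(Z)_i = I(y)_i$ for $i \le j+1$. It follows that $\rho(Z) \le j$.
  Thus $I(Z)$ is generated in degrees at most $j+1$, and it is contained
  in $I(y)$.
\end{proof}

\begin{prop}
  \label{prop:structure}
  Let $y$ be a non-zero functional on $S_n$, and suppose that
  $r = \chi_y(k)$ is less than $n$. Then one of the following holds.
  \begin{enumerate}[\upshape (I)]
  \item There is a finite scheme $Z$ of length $r$ such that
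    $\rho(Z) \le k$ and $I(Z) \subseteq I(y)$, with equality in all
    degrees up to $k'$.
  \item We have $n = 2k$, and there are a non-zero $\Lambda \in S_1$ and
    a finite scheme $Z'$ of length $r-k-1$ such that
    \[
      I(y)_k = \Lambda I(Z')_{k-1}, \qquad \Lambda I(Z') \subseteq I(y).
    \]
  \end{enumerate}
\end{prop}

\begin{proof}
  Since $1 \le r \le 2k$, we have $k \ge 1$ and $g_y(k) \le 1$. If
  $g_y(k') = 0$, then Lemma \ref{lem:flat} gives (I). So assume that
  $g_y(k) = g_y(k') = 1$.

  We claim that $I(y)_k$ has a common linear factor $\Lambda$. If
  $g_y(k+1) = 1$, which is the case when $n$ is odd, then $I(y)_{k+1}$
  has such a factor by Lemma \ref{lem:green}(iii), and hence so does
  $I(y)_k$. If $g_y(k+1) = 0$, then $n = 2k$, and \eqref{eq:duality}
  gives
  \[
    g_y(0) + \dots + g_y(k) = r \le 2k-1.
  \]
  Thus $g_y(j) \le 1$ for some $j$ with $1 \le j \le k-1$. It follows
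  that $g_y(k-1) = g_y(k) = 1$, and Lemma \ref{lem:green}(iii) applies
  again.

  Put $y' = \Lambda y$ and $s = r-k-1$. Then
  $I(y)_k = \Lambda I(y')_{k-1}$, so $\chi_{y'}(k-1) = s \le k-1$. If
  $y' = 0$, take $Z'$ empty. Otherwise $s \ge 1$ and $k \ge 2$, and
  $g_{y'}(k-1) = 0$ by Lemma \ref{lem:green}(i). We then take for $Z'$
  the scheme attached to $y'$ by Lemma \ref{lem:flat} with $j = k-1$. In
  both cases $Z'$ has length $s$, the relations in (II) hold, and
  $\chi_{y'}(k) = s$. If $n$ were odd, we would also have
  $I(y)_{k+1} = \Lambda I(y')_k$ and $\chi_y(k+1) = r$, whence
  $\chi_{y'}(k) = s-1$. So $n$ is even.
\end{proof}

Our last lemma is the dual form of a special case of a theorem of Conca
and Herzog \cite{CH} on products of linear ideals.

\begin{lem}
  \label{lem:products}
  Let $p_1, \dots, p_d$ be distinct points of $\PP^2(\CC)$, and let $y$
  be a functional on $S_N \otimes \CC$, where $N \ge d$. Suppose that
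  $\ell_1 \cdots \ell_d \, y = 0$ for all linear forms $\ell_\nu$ with
  $\ell_\nu(p_\nu) = 0$. Then $y$ is a linear combination of the
  evaluations $\mathrm{ev}_{p_\nu}$ at representatives of these points.
\end{lem}

\begin{proof}
  This is clear for $d=1$, and we use induction on $d$. Let $\ell, \ell'$
  be a basis of the linear forms vanishing at $p_d$, with
  $\ell(p_\nu) \ne 0$ for $\nu<d$. Both $\ell y$ and $\ell' y$ are
  combinations of the $\mathrm{ev}_{p_\nu}$ with $\nu<d$. After
  subtracting such a combination from $y$, we may assume that
  $\ell y = 0$. Write $\ell' y = \sum_{\nu<d} c_\nu \mathrm{ev}_{p_\nu}$.
  Then $\sum_{\nu<d} c_\nu \ell(p_\nu) \mathrm{ev}_{p_\nu}$ vanishes in
  degree $N-2 \ge d-2$, where any $d-1$ points impose independent
  conditions. So $\ell' y = 0$, and $y$ is a multiple of
  $\mathrm{ev}_{p_d}$.
\end{proof}

\section{Heights of finite schemes}
\label{sec:heights}

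We give $S_j \otimes \CC$ the Hermitian norm $\norm{\cdot}$ for which the
monomials are orthonormal. The height $h(W)$ of a subspace $W$ of $S_j$
is the logarithm of the covolume of the lattice of integer forms in $W$.
It is the logarithm of the norm of a primitive Pl\"ucker vector of $W$.
Thus $h(W) \ge 0$, and $W$ has the same height as its orthogonal
complement; see \cite{Sch1}. For a finite scheme $Z$, we put
\[
  h(Z) = \sum_p m_p h(p),
\]
where $h(p)$ is the absolute logarithmic Weil height. Suppose that $D$ is
a non-zero integer polynomial in the coefficients of a linear form
$\ell$, and that $D$ is proportional to $\prod_p \ell(p)^{m_p}$. By the
lemmas of Gauss and Gelfond \cite[Section 1.6]{BG},
\begin{equation}
  \label{eq:chow}
  h(Z) \le \log \norm{D} + O(1).
\end{equation}
Here and below, all degrees and lengths are at most $n$.

\begin{lem}
  \label{lem:heights}
  Let $Z$ be a non-empty finite scheme and put $\rho = \rho(Z)$.
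  \begin{enumerate}[\upshape (i)]
  \item If $C$ is a primitive integer form and $W$ is a subspace of
    $S_j$, then $h(CW) = h(W) + (\dim W) \log \norm{C} + O(1)$.
  \item If $j \ge \rho$, then $h(I(Z)_{j+1}) \ge h(I(Z)_j) + h(Z) - O(1)$.
  \item If $Z$ is of type {\upshape (b)}, then
    $h(Z) \le 2 h(I(Z)_\rho) + O(1)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  By Gauss's lemma, multiplication by $C$ maps the integer forms of $W$
  onto those of $CW$. Moreover $\norm{CP} \asymp \norm{C}\norm{P}$ for
  all real forms $P$. This proves (i).

  For (ii), give $(S_j/I(Z)_j) \otimes \RR$ the quotient norm. The image
  of the integer forms is a lattice of covolume $\exp(-h(I(Z)_j))$.
  Multiplication by an integer linear form $\ell$ maps it into the
  corresponding lattice in degree $j+1$, which has the same rank. Let
  $D(\ell)$ be the determinant of this map in bases of the two lattices.
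  This is an integer polynomial in the coefficients of $\ell$. Dividing
  by powers of a linear form without zeros on $Z$ identifies both
  quotients with the coordinate ring of $Z$. Hence $D$ is a non-zero
  multiple of $\prod_p \ell(p)^{m_p}$. For real $\ell$ with
  $\norm{\ell} \le 1$, multiplication by $\ell$ has bounded operator
  norm, so that
  \[
    |D(\ell)| \exp(-h(I(Z)_{j+1})) \ll \exp(-h(I(Z)_j)).
  \]
  Now (ii) follows from \eqref{eq:chow}.

  For (iii), take $C$ primitive. Choose $G$ so that, together with the
  products of $C$ by the monomials of degree $\rho-2$, it forms a basis
  of the integer forms in $I(Z)_\rho$. Let $G^\perp$ be the component of
  $G$ orthogonal to $CS_{\rho-2}$. By (i),
  \[
    h(I(Z)_\rho) = \binom{\rho}{2} \log\norm{C}
    + \log\norm{G^\perp} + O(1).
  \]
  The resultant $\mathrm{Res}(C,G,\ell)$ is an integer polynomial in
  $\ell$ and a non-zero multiple of $\prod_p \ell(p)^{m_p}$. It is
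  homogeneous of degree $\rho$ in $C$ and of degree $2$ in $G$, and it
  does not change when a multiple of $C$ is added to $G$; see \cite{Jou}.
  So \eqref{eq:chow} gives
  \[
    h(Z) \le \rho \log\norm{C} + 2\log\norm{G^\perp} + O(1).
  \]
  Since $\rho \le 2\binom{\rho}{2}$ and $\norm{C} \ge 1$, this proves
  (iii).
\end{proof}

Combining (ii) and (iii), we obtain the inequality announced in Section
\ref{sec:results}.

\begin{cor}
  \label{cor:key}
  Let $Z$ be a finite scheme of length $r \ge 1$ with
  $\rho = \rho(Z) \le k$. Then
  \begin{equation}
    \label{eq:key1}
    h(I(Z)_k) + h(I(Z)_{k'}) \ge 2h(I(Z)_\rho) + (n-2\rho) h(Z) - O(1).
  \end{equation}
  If $Z$ is of type {\upshape (a)} or {\upshape (b)}, then
  \begin{equation}
    \label{eq:key2}
    h(I(Z)_k) + h(I(Z)_{k'}) \ge (n+1-r) h(Z) - O(1).
  \end{equation}
\end{cor}

\section{The upper bound for the exponents $\hl_n$}
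\label{sec:upper}

In this section we prove \eqref{eq:main}. A non-zero family $y$ with
$L(y)<1$ has $y_0 \ne 0$, so it stays non-zero when we discard the
monomials involving $\theta_3, \dots, \theta_m$. We may therefore assume
that $m=2$. We identify $\theta$ with $(1,\theta_1,\theta_2)$, and we view
$y$ as the functional on $S_n$ which takes the value $y_a$ at
$x_0^{n-a_1-a_2} x_1^{a_1} x_2^{a_2}$. Then
\begin{equation}
  \label{eq:basic}
  |y(P) - y_0 P(\theta)| \ll \norm{P} L(y), \qquad
  P \in S_n \otimes \CC.
\end{equation}

Assume throughout the section that $\theta$ is admissible and that
\eqref{eq:main} fails. The function $\psi_{n,\theta}$ is a positive
non-increasing step function tending to zero. So there are non-zero
integer functionals $y^{(1)}, y^{(2)}, \dots$, with increasing norms
$X_i$ and decreasing errors $L_i = L(y^{(i)})$, such that
$\psi_{n,\theta}(X) = L_i$ for $X_i \le X < X_{i+1}$. Define $T_i$ and
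$\kappa_i$ by
\[
  X_i = e^{nT_i}, \qquad L_i = e^{-T_{i+1}-\kappa_i}.
\]
Our assumption means that $\kappa_i \to \infty$. We write
$I^{(i)} = I(y^{(i)})$ and $r_i = \chi_{y^{(i)}}(k)$, and we consider
only large $i$. Then $|y^{(i)}_0| \asymp X_i$. By \eqref{eq:basic}, every
form $P \in I^{(i)} \otimes \CC$ of degree at most $n$ satisfies
\begin{equation}
  \label{eq:small}
  |P(\theta)| \ll \norm{P} L_i/X_i \le \norm{P} e^{-(n+1)T_i-\kappa_i}.
\end{equation}
As $\theta$ is admissible, no non-zero rational form of degree at most
$n$ belongs to infinitely many of the ideals $I^{(i)}$.

\begin{lem}
  \label{lem:hankel}
  The following hold for all large $i$.
  \begin{enumerate}[\upshape (i)]
  \item We have $1 \le r_i \le n$ and
    \begin{equation}
      \label{eq:hankel}
      h(I^{(i)}_k) + h(I^{(i)}_{k'}) \le (n+1-r_i) T_i + O(1).
    \end{equation}
  \item Every integer form $P \in I^{(i)}$ of degree at most $n$ with
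    $\log\norm{P} \le T_i + c$ belongs to $I^{(i-1)}$. Here $c$ is any
    constant fixed in advance.
  \item If $r_i = n$, then $I^{(i)}_j \subseteq I^{(i-1)}_j$ for all
    $j \le k'$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Consider the integer matrix $(y^{(i)}(MM'))$, where $M$ and $M'$ run
  over the monomials of degrees $k$ and $k'$. Its rank is $r_i \ge 1$,
  and its kernels on the two sides are $I^{(i)}_k$ and $I^{(i)}_{k'}$.
  Its $r_i$-th exterior power is a non-zero integer multiple of the
  tensor product of primitive Pl\"ucker vectors of its column space and
  row space. The matrix differs by $O(L_i)$ from a matrix of rank one
  with entries $O(X_i)$, so its minors of order $r_i$ are
  $O(X_i L_i^{r_i-1})$. Hence
  \[
    0 \le h(I^{(i)}_k) + h(I^{(i)}_{k'})
    \le (n+1-r_i)T_i - (r_i-1)\kappa_i + O(1),
  \]
  and (i) follows.

  Let $P$ be as in (ii) and let $M$ be a monomial of degree $n - \deg P$.
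  By \eqref{eq:basic} and \eqref{eq:small},
  \[
    |y^{(i-1)}(PM)| \ll X_{i-1}|P(\theta)| + \norm{P} L_{i-1}
    \ll \norm{P} L_{i-1} \le e^{c-\kappa_{i-1}}.
  \]
  So the integer $y^{(i-1)}(PM)$ is zero.

  If $r_i = n$, then $h(I^{(i)}_{k'}) \le T_i + O(1)$. By Minkowski's
  second theorem, $I^{(i)}_{k'}$ is spanned by integer forms of norm
  $O(e^{T_i})$, and (ii) gives (iii) for $j = k'$. A form $P$ of degree
  $j<k'$ belongs to $I(y)$ if and only if $PS_{k'-j} \subseteq I(y)$, so
  the other cases follow.
\end{proof}

We now measure how well $\theta$ is approximated by lines and by
algebraic points. For a non-zero vector $p \in \CC^3$, let
$\ell_{p,0}, \ell_{p,1}, \ell_{p,2}$ be the coordinates of $p \wedge x$.
They span the linear forms vanishing at $p$, and they satisfy
\begin{equation}
  \label{eq:forms}
  \norm{\ell_{p,a}} \le \norm{p}, \qquad
  \max_a |\ell_{p,a}(\theta)| \asymp \norm{p}\,\delta(p),
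  \qquad \text{where } \delta(p) =
  \frac{\norm{p \wedge \theta}}{\norm{p}\norm{\theta}}.
\end{equation}
For a finite scheme $Z$, put $v(Z) = -\sum_p m_p \log \delta(p)$. For the
line defined by a primitive integer linear form $\Lambda$, put
$h(\Lambda) = \log\norm{\Lambda}$ and
$v(\Lambda) = h(\Lambda) - \log|\Lambda(\theta)|$.

By a \emph{prime cycle} we mean either a rational line, or a reduced
finite scheme $Y$ which consists of a single Galois orbit of at most $n$
points and has $\rho(Y) \le k$. The \emph{excess} of a prime cycle is
\[
  E(Y) = v(Y) - (n+1)h(Y).
\]
It is finite, because $\theta$ is admissible. The first of the next two
propositions produces prime cycles of large excess, and the second one
exploits them.

\begin{prop}
  \label{prop:produce}
  For every large $i$ with $r_i<n$, there is a prime cycle $Y_i$ with
  $E(Y_i) \ge \kappa_i/n - O(1)$ and with the following property. Either
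  $Y_i$ is a rational point, or every primitive integer linear form in
  $I^{(i)}$ has height at most $T_i + O(1)$.
\end{prop}

\begin{proof}
  We drop the index $i$ and write $u_j = h(I_j)$. We first show that we
  are in one of two situations.
  \begin{enumerate}[(A)]
  \item Alternative (I) of Proposition \ref{prop:structure} holds, and
    $h(Z) \le T + O(1)$.
  \item There are an integer $t$ with $1 \le t \le k$, a primitive linear
    form $\Lambda$ and a finite scheme $Z'$ of length $s<t$ such that
    $I_t = \Lambda I(Z')_{t-1}$, $\Lambda I(Z') \subseteq I$ and
    \[
      h(\Lambda) + h(Z') \le T/2 + O(1).
    \]
  \end{enumerate}

  Suppose that (I) holds. If $Z$ is of type (a) or (b), then
  \eqref{eq:key2} and \eqref{eq:hankel} give (A). If $Z$ is of type (c),
  we may assume that $h(Z) > T$. We then put $t = \rho(Z)$ and take
  $\Lambda$ and $Z'$ from Lemma \ref{lem:types}. Since $n - 2t \ge 0$,
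  the inequalities \eqref{eq:key1} and \eqref{eq:hankel} give
  \begin{equation}
    \label{eq:ut}
    2u_t \le (2t+1-r)T + O(1).
  \end{equation}
  If (II) holds, we put $t = k$ and take $\Lambda$ and $Z'$ from there.
  Then \eqref{eq:ut} is the same as \eqref{eq:hankel}.

  In both of these cases $Z'$ has length $s = r-t-1 < t$, so that
  $2t+1-r = t-s \ge 1$. We normalise $\Lambda$ to be primitive. The space
  $I(Z')_{t-1}$ has dimension $\binom{t+1}{2} - s \ge t-s$. If $Z'$ is
  not empty, then $\rho(Z') \le s-1$, and Lemma \ref{lem:heights}(ii)
  shows that this space has height at least $(t-s)h(Z') - O(1)$. The same
  bound is trivial when $Z'$ is empty. By Lemma \ref{lem:heights}(i),
  \[
    u_t \ge (t-s)\bigl(h(\Lambda) + h(Z')\bigr) - O(1).
  \]
  Together with \eqref{eq:ut}, this gives (B).

  In situation (A), choose for each point $p$ of $Z$ an index $a(p)$
  which realises the maximum in \eqref{eq:forms}. The form
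  $\prod_p \ell_{p,a(p)}^{m_p}$ has degree $r$ and belongs to
  $I(Z) \otimes \CC$. So \eqref{eq:small} gives
  \[
    v(Z) \ge (n+1)T + \kappa - O(1).
  \]
  In situation (B), we multiply the corresponding form for $Z'$ by
  $\Lambda$, and obtain the same lower bound for $v(\Lambda) + v(Z')$.
  The Galois orbits contained in $Z$ or in $Z'$ are prime cycles. In each
  situation we thus have at most $n$ prime cycles, counted with
  multiplicity, whose excesses add up to at least $\kappa - O(1)$. Let
  $Y$ be one with the largest excess. Then $E(Y) \ge \kappa/n - O(1)$.

  Finally, let $\Lambda_1 \in I$ be a primitive linear form. In situation
  (B), the form $\Lambda$ divides $\Lambda_1^t$, so
  $\Lambda_1 = \pm\Lambda$ has height at most $T/2 + O(1)$. In situation
  (A), the form $\Lambda_1$ vanishes on $Z$. If $Y$ is not a rational
  point, it contains two distinct points $p$ and $q$. The coefficient
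  vector of $\Lambda_1$ is then proportional to $p \wedge q$, and
  \[
    h(\Lambda_1) \le h(p) + h(q) + O(1) \le h(Z) + O(1) \le T + O(1).
    \qedhere
  \]
\end{proof}

\begin{prop}
  \label{prop:exploit}
  Let $n \ge 2$, and consider a sequence of prime cycles whose excess
  tends to infinity. Then only finitely many of its terms are rational
  points, and $I^{(i)}_1 \ne 0$ for infinitely many $i$.
\end{prop}

\begin{proof}
  Let $Y$ run through the sequence. There are only finitely many prime
  cycles of bounded height, so $h = h(Y)$ tends to infinity. Let $B>0$ be
  a constant to be chosen below, and let $i$ be the index with
  \[
    T_i \le h - B < T_{i+1}.
  \]
  Then $i \to \infty$, and
  \[
    \eta := e^{h}\bigl(X_i e^{-v(Y)} + L_i\bigr)
    \le e^{-E(Y)} + e^{B-\kappa_i} \longrightarrow 0.
  \]
  Put $y = y^{(i)}$. We show that, far enough along the sequence, $Y$ is
  not a rational point and $I(y)_1 \ne 0$.

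  If $Y$ is the line defined by a primitive form $\Lambda$, then
  \eqref{eq:basic} gives $|y(\Lambda M)| \ll \eta$ for all monomials $M$
  of degree $n-1$. Hence $\Lambda \in I(y)$.

  Now let $Y$ consist of $d$ conjugate points. Represent them by vectors
  $p_1, \dots, p_d$ with coordinates in a Galois number field
  $K \subset \CC$. For a monomial $M$ of degree $n-d$ and any indices
  $a_1, \dots, a_d$, consider the number
  \[
    \gamma = y(M \ell_{p_1,a_1} \cdots \ell_{p_d,a_d}) \in K.
  \]
  At a finite place $w$ of $K$ we have
  $|\gamma|_w \le \prod_\nu \norm{p_\nu}_w$, where $\norm{\cdot}_w$ is
  the maximum norm. An automorphism $\sigma$ of $K$ permutes the points
  of $Y$, so \eqref{eq:basic} and \eqref{eq:forms} give
  \[
    |\sigma\gamma| \ll \bigl(X_i e^{-v(Y)} + L_i\bigr)
    \prod_\nu \norm{\sigma p_\nu}.
  \]
  If $\gamma \ne 0$, the product formula yields $1 \ll \eta$. So all the
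  numbers $\gamma$ vanish once $\eta$ is small enough, and Lemma
  \ref{lem:products} shows that $y = \sum_\nu c_\nu \mathrm{ev}_{p_\nu}$.

  Since $\rho(Y) \le k$, the evaluations at the $p_\nu$ are linearly
  independent in every degree from $k$ onwards. In particular, the
  $c_\nu$ are uniquely determined and lie in $K$. As $y$ is rational and
  non-zero, the set of points with $c_\nu \ne 0$ is Galois stable and
  non-empty, so it is all of $Y$. For $P \in S_j$ with $j \le k'$, the
  functional $Py = \sum_\nu c_\nu P(p_\nu) \mathrm{ev}_{p_\nu}$ lives in
  degree $n-j \ge k$. It therefore vanishes if and only if $P \in I(Y)$.
  Thus
  \[
    I(y)_j = I(Y)_j \quad (j \le k'), \qquad r_i = d.
  \]
  If $Y$ is of type (a) or (b), then \eqref{eq:key2} and
  \eqref{eq:hankel} give $h \le T_i + c_0$, with a constant $c_0$ that
  does not depend on $B$. We choose $B > c_0$, which makes this
  impossible. So $Y$ is of type (c). In particular it is not a rational
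  point, since a rational point is of type (a). The rational line
  $\Lambda = 0$ of Lemma \ref{lem:types} meets the orbit $Y$, and hence
  contains it. So $\Lambda \in I(Y)_1 = I(y)_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (first assertion)]
  Suppose first that $r_i = n$ for all large $i$. By Lemma
  \ref{lem:hankel}(iii), the spaces $I^{(i)}_{k'}$ eventually form a
  decreasing sequence. They are non-zero, because
  $\dim S_{k'} > 2k' \ge n$. So some non-zero form of degree $k'$ belongs
  to $I^{(i)}$ for all large $i$, which we have seen to be impossible.

  Hence $r_i<n$ for infinitely many $i$, and in particular $n \ge 2$. We
  apply Proposition \ref{prop:exploit} to the cycles $Y_i$ attached to
  these indices by Proposition \ref{prop:produce}. It shows that $Y_i$ is
  not a rational point when $i$ is large. By Proposition
  \ref{prop:produce} and Lemma \ref{lem:hankel}(ii), we get
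  \[
    I^{(i)}_1 \subseteq I^{(i-1)}_1
  \]
  for all large $i$ with $r_i<n$. By Lemma \ref{lem:hankel}(iii), this
  inclusion also holds for all large $i$ with $r_i = n$. So the spaces
  $I^{(i)}_1$ are eventually constant. By Proposition \ref{prop:exploit},
  infinitely many of them are non-zero. Thus one non-zero rational linear
  form belongs to $I^{(i)}$ for all large $i$. This contradiction proves
  \eqref{eq:main}.
\end{proof}

\section{Points with the largest exponent}
\label{sec:examples}

The examples follow Khintchine's method \cite{Khi} for constructing
singular points, which is also used in \cite{PR1, Poe}. One moves from a
rational point to a much more complicated one along a rational line, and
then changes the line.

Let $b_1, \dots, b_m$ be linearly independent vectors in $\ZZ^m$, and
extend this list periodically by $b_{i+m} = b_i$. Let $(a_i)$ be an
increasing sequence of positive integers with $a_{i+1}/a_i \to \infty$.
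Put $q_i = 2^{a_i}$ and
\begin{equation}
  \label{eq:theta}
  \theta = \sum_{j \ge 1} \frac{b_j}{q_j}, \qquad
  \theta^{(i)} = \sum_{j=1}^{i} \frac{b_j}{q_j}.
\end{equation}
Then $|\theta - \theta^{(i)}| \ll 1/q_{i+1}$.

\begin{lem}
  \label{lem:independent}
  The coordinates of the point $\theta$ in \eqref{eq:theta} are
  algebraically independent.
\end{lem}

\begin{proof}
  Otherwise, let $P$ be a non-zero integer polynomial of least degree
  with $P(\theta) = 0$. The number $q_i^{\deg P} P(\theta^{(i)})$ is an
  integer and tends to zero, so $P(\theta^{(i)}) = 0$ for all large $i$.
  Hence
  \[
    q_i \bigl( P(\theta^{(i-1)} + b_i/q_i) - P(\theta^{(i-1)}) \bigr) = 0
  \]
  for all large $i$. Letting $i$ tend to infinity in a residue class
  modulo $m$, we find that the derivative of $P$ in each direction $b_j$
  vanishes at $\theta$. By minimality, these derivatives vanish
  identically. So $P$ is constant, which is absurd.
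\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (second assertion)]
  We may assume that $\varphi$ is non-decreasing. Take for
  $b_1, \dots, b_m$ the standard basis, and for $i \ge m$ put
  $D_i = (q_i q_{i-1} \cdots q_{i-m+1})^n$. If $f$ is an integer
  polynomial of degree at most $n$ in each variable, then
  $D_i f(\theta^{(i)})$ is an integer, and
  \begin{equation}
    \label{eq:approx}
    |D_i f(\theta) - D_i f(\theta^{(i)})| \ll D_i/q_{i+1}
    \le q_i^{mn}/q_{i+1}.
  \end{equation}
  Applying this to the monomials of degree at most $n$, we get a constant
  $c$ such that
  \[
    \psi_{n,\theta}(X) \ll q_i^{mn}/q_{i+1}
    \qquad \text{for } cD_i \le X < cD_{i+1}.
  \]
  Let $X$ lie in this range, with $i$ large. If $X \le q_{i+1}^{1/2}$,
  then $X^{1/n}\psi_{n,\theta}(X) \le 1$. In any case
  $X^{1/n} \ll q_{i+1} q_i^{m-1}$, so that
  $X^{1/n}\psi_{n,\theta}(X) \le q_i^{mn+m}$. It therefore suffices to
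  let $(a_i)$ grow so fast that
  $\varphi(q_{i+1}^{1/2}) \ge q_i^{mn+m}$ for all $i$. There are
  uncountably many such sequences, and each of them can be read off from
  the binary expansions of the coordinates of $\theta$.
\end{proof}

Since $D_{i+1} = q_{i+1}^{n+o(1)}$, the estimate \eqref{eq:approx} gives
the exponent $1/n$ without any further growth condition on $(a_i)$. This
justifies the example with $a_i = i!$ in Section \ref{sec:results}.

\begin{proof}[Proof of Corollary \ref{cor:varieties}]
  The uniform exponent is invariant under rational changes of
  coordinates. So we may assume that the list $f_0, \dots, f_M$ begins
  with the monomials of degree at most $n$ in $t_1, t_2$, and that
  $f_0 = 1$. Take a point of $V$ with linearly independent coordinates.
  Its initial coordinates define a point of the Veronese surface. Up to a
  common factor, they are thus the monomials in an admissible point of
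  $\RR^2$. Discarding the other coordinates does not decrease the uniform
  exponent, so $\hl(V) \le 1/n$ by \eqref{eq:main}.

  Conversely, let $\theta$ be as in the preceding proof. The point
  $(f_0(\theta) : \dots : f_M(\theta))$ has linearly independent
  coordinates by Lemma \ref{lem:independent}, and its uniform exponent is
  at least $1/n$ by \eqref{eq:approx}.
\end{proof}

\section{Hypersurfaces with a prescribed leading form}
\label{sec:hyper}

The first part of Theorem \ref{thm:hyper} follows from Theorem
\ref{thm:main} by the duality argument of Davenport and Schmidt
\cite{DS}.

\begin{proof}[Proof of Theorem \ref{thm:hyper}(i)]
  For $U \ge 1$, let $\mathcal{C}(U)$ be the convex body of real
  polynomials $P = \sum P_a t^a$ of degree at most $n$ with
  \[
    |P(\theta)| \le U^{-n}, \qquad |P_a| \le U \quad (a \ne 0).
  \]
  We have
  $\sum_a P_a y_a = y_0 P(\theta) + \sum_{a \ne 0} P_a(y_a - y_0\theta^a)$.
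  Hence, up to bounded dilations, the polar body of $\mathcal{C}(U)$ is
  given by $|y_0| \le U^n$ and $L(y) \le U^{-1}$. By \eqref{eq:main}, its
  first minimum is bounded away from zero for an unbounded set of values
  of $U$. For these $U$, Mahler's theorem on polar bodies
  \cite[Chapter VIII]{Cas} shows that the last minimum of
  $\mathcal{C}(U)$ is bounded. So there is a constant $c_1$ such that
  every translate of $c_1\mathcal{C}(U)$ contains an integer polynomial.

  Let $A$ be a constant. Choose an integer polynomial
  \[
    P \in -F(\theta) + AU(t_1 - \theta_1) + c_1 \mathcal{C}(U),
  \]
  and put $Q = F+P$. If $A$ is large enough, then
  \[
    |Q(\theta)| \le c_1 U^{-n}, \qquad
    \frac{\partial Q}{\partial t_1}(\theta) \ge U, \qquad
    H(Q) \asymp U.
  \]
  The second derivatives of $Q$ are $O(U)$ near $\theta$. For large $U$,
  the polynomial $Q$ therefore has a real zero at distance $O(U^{-n-1})$
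  from $\theta$, on the line through $\theta$ parallel to the first axis.
  As $U$ is unbounded, we obtain infinitely many such $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyper}(ii)]
  Choose linearly independent vectors $b_1, \dots, b_m \in \ZZ^m$ at
  which $F$ does not vanish, and define $\theta$ by \eqref{eq:theta}. Let
  $Q \in \mathcal{P}_F$. Since $Q-F$ has degree at most $n$, we have
  \[
    q_i^n Q(\theta^{(i)}) \equiv q_i^n F(\theta^{(i)})
    = q_i^{-1} F(b_i + q_i\theta^{(i-1)}) \pmod 1.
  \]
  We expand $F$ around $b_i$. As soon as $q_{i-1}^2$ divides $q_i$, the
  terms of order at least two contribute integers, so that
  \[
    q_i^n Q(\theta^{(i)}) \equiv \frac{F(b_i)}{q_i}
    + \nabla F(b_i) \cdot \theta^{(i-1)} \pmod 1.
  \]
  By Euler's identity, the integer vectors $\nabla F(b_j)$ are non-zero.
  By Lemma \ref{lem:independent}, the $m$ numbers
  $\nabla F(b_j) \cdot \theta$ are irrational. Hence there are positive
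  constants $c_2$, $c_3$ and $i_0$, independent of $Q$, such that
  \[
    |Q(\theta^{(i)})| \ge c_2 q_i^{-n}, \qquad
    |Q(\theta) - Q(\theta^{(i)})| \le c_3 H(Q)/q_{i+1}
    \qquad (i \ge i_0).
  \]
  Let $i$ be the least index with $2c_3 H(Q) \le c_2 q_{i+1} q_i^{-n}$.
  It tends to infinity with $H(Q)$, and its minimality gives
  $q_i \ll H(Q) q_{i-1}^n$, whence $q_i \le H(Q)^{1+o(1)}$. Therefore
  \[
    |Q(\theta)| \ge \tfrac12 c_2 q_i^{-n} \ge H(Q)^{-n-o(1)}.
  \]
  If $\alpha \in \CC^m$ is a zero of $Q$ with $|\theta - \alpha| \le 1$,
  then $|Q(\theta)| \ll H(Q)|\theta - \alpha|$, and the assertion
  follows.
\end{proof}

\section{Concluding remarks}
\label{sec:remarks}

The two proofs in Section \ref{sec:hyper} also give an optimal
quantitative version of Kronecker's theorem for polynomial values. Let
$m \ge 2$, let $\theta$ be admissible and let $\beta$ be real. The
translates $\beta + c_1\mathcal{C}(U)$ show that, for arbitrarily large
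$U$, there is an integer polynomial $P$ of degree at most $n$ with
$H(P) \ll U$ and $|P(\theta) - \beta| \ll U^{-n}$. The point of Theorem
\ref{thm:hyper}(ii), with $\beta = -F(\theta)$, shows that the exponent
$n$ cannot be increased.

The proof of \eqref{eq:main} uses less than admissibility. It is enough
that $(\theta_1,\theta_2)$ lies on no curve of degree at most
$\lceil n/2 \rceil$ defined over $\QQ$, and that it does not generate a
number field of degree at most $n$.

Finally, the argument shows why the case $m=1$ is different. An
approximation rate $o(X^{-1/n})$ cannot be kept up while passing from one
rational line to another, because the passage leads through a rational
point or through an orbit which is not collinear, and \eqref{eq:key2}
excludes both. An orbit of $d \ge 2$ points on a fixed line has
$\rho = d-1$ and is of type (c). For such orbits \eqref{eq:key2} is not
available, and Roy's examples \cite{Roy1} show that the exponent $1/n$
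can then be exceeded.

\begin{thebibliography}{99}

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine
    geometry}, Cambridge University Press, 2006.

\bibitem{Cas} J.~W.~S. Cassels, \emph{An introduction to the geometry of
    numbers}, Springer, 1959.

\bibitem{CH} A.~Conca and J.~Herzog, \emph{Castelnuovo--Mumford
    regularity of products of ideals}, Collect. Math. \textbf{54} (2003),
  137--152.

\bibitem{CF} R.~E. Curto and L.~A. Fialkow, \emph{Solution of the
    truncated complex moment problem for flat data}, Mem. Amer. Math.
  Soc. \textbf{119} (1996), no.~568.

\bibitem{DS} H.~Davenport and W.~M. Schmidt, \emph{Approximation to real
    numbers by algebraic integers}, Acta Arith. \textbf{15} (1969),
  393--416.

\bibitem{Gre} M.~Green, \emph{Restrictions of linear series to
    hyperplanes, and some results of Macaulay and Gotzmann}, Algebraic
  curves and projective geometry, Lecture Notes in Math. 1389, Springer,
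  1989, 76--86.

\bibitem{IK} A.~Iarrobino and V.~Kanev, \emph{Power sums, Gorenstein
    algebras, and determinantal loci}, Lecture Notes in Math. 1721,
  Springer, 1999.

\bibitem{Jou} J.-P. Jouanolou, \emph{Le formalisme du r\'esultant}, Adv.
  Math. \textbf{90} (1991), 117--263.

\bibitem{Khi} A.~Khintchine, \emph{\"Uber eine Klasse linearer
    diophantischer Approximationen}, Rend. Circ. Mat. Palermo \textbf{50}
  (1926), 170--195.

\bibitem{KM} D.~Kleinbock and N.~Moshchevitin, \emph{Simultaneous
    Diophantine approximation: sums of squares and homogeneous
    polynomials}, Acta Arith. \textbf{190} (2019), 87--100.

\bibitem{Lau} M.~Laurent, \emph{Simultaneous rational approximation to
    the successive powers of a real number}, Indag. Math. (N.S.)
  \textbf{14} (2003), 45--53.

\bibitem{Poe} A.~Po\"els, \emph{A class of maximally singular sets for
    rational approximation}, Int. J. Number Theory \textbf{16} (2020);
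  arXiv:1909.12159.

\bibitem{PR1} A.~Po\"els and D.~Roy, \emph{Rational approximation to real
    points on quadratic hypersurfaces}, J. Lond. Math. Soc. (2)
  \textbf{103} (2021); arXiv:1909.01499.

\bibitem{PR2} A.~Po\"els and D.~Roy, \emph{Simultaneous rational
    approximation to successive powers of a real number}, Trans. Amer.
  Math. Soc. \textbf{375} (2022), 6385--6415.

\bibitem{Roy1} D.~Roy, \emph{Approximation to real numbers by cubic
    algebraic integers. I}, Proc. London Math. Soc. (3) \textbf{88}
  (2004), 42--62.

\bibitem{Roy2} D.~Roy, \emph{Approximation to real numbers by cubic
    algebraic integers. II}, Ann. of Math. (2) \textbf{158} (2003),
  1081--1087.

\bibitem{Roy3} D.~Roy, \emph{Rational approximation to real points on
    conics}, Ann. Inst. Fourier \textbf{63} (2013); arXiv:1205.4600.

\bibitem{Sch1} W.~M. Schmidt, \emph{On heights of algebraic subspaces and
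    diophantine approximations}, Ann. of Math. (2) \textbf{85} (1967),
  430--472.

\bibitem{Sch2} W.~M. Schmidt, \emph{Diophantine approximation by
    algebraic hypersurfaces and varieties}, Trans. Amer. Math. Soc.
  \textbf{359} (2007), 2221--2241.

\end{thebibliography}

\end{document}
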